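\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}[1]{[\![#1]\!]}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mean}{mean}

\begin{document}
\title[Hydrodynamics of heated granular gases]{On the hydrodynamic limit
for diffusively heated granular gases of arbitrary inelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive compressible fluid dynamics from the Boltzmann equation for
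three-dimensional inelastic hard spheres in a heat bath, for every fixed
restitution coefficient $0<\alpha<1$. The initial datum is analytic in the
space variable and may be arbitrarily far from local equilibrium. We show that
the solution exists on a time interval independent of the Knudsen number
$\eps$. After an initial layer it is $O(\eps)$-close to a local steady state
whose density and velocity solve the Euler equations with pressure
proportional to $\rho^{1/3}$. The stress obeys Newton's law up to
$O(\eps^2)$. The proof rests on two estimates for the collision operator that
need no smallness of the inelasticity.
\end{abstract}
\maketitle

\section*{Introduction}

Rapid granular flows are routinely described by fluid equations, obtained from
the inelastic Boltzmann equation by formal expansion. The usual justification
of such expansions is the $H$-theorem, which makes collisions drive the gas to
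a known local equilibrium. Inelastic collisions have no comparable theorem. How
much inelasticity a hydrodynamic description can tolerate is a long-standing
question of the subject; see the discussion in \cite[Section 1.1]{ALT}.

We address this question for the gas heated by white noise \cite{WM,vNE}.
Observed on length and time scales $1/\eps$, it obeys
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=\frac1\eps\big(Q(f,f)+\Delta_vf\big),
\qquad x\in\T^3,\quad v\in\R^3 .
\end{equation}
Here $Q$ is the hard sphere operator with restitution coefficient
$\alpha\in(0,1)$. This coefficient is arbitrary, and it stays fixed as
$\eps\to0$.

The space-homogeneous equation
\begin{equation}\label{HE}
\partial_tf=Q(f,f)+\Delta_vf
\end{equation}
was studied by Gamba, Panferov and Villani \cite{GPV}. They constructed smooth
solutions and steady states. They left open whether the steady states are
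radial, unique and attracting, and a hydrodynamic limit depends on the answers.
Mischler and Mouhot \cite{MM} obtained uniqueness and stability for $\alpha$
close to $1$, and Alonso and Lods \cite{AL} treated weakly inelastic
viscoelastic particles. Tristani \cite{Tr} proved stability under inhomogeneous
perturbations, again for $\alpha$ close to $1$. For the unheated gas, Alonso,
Lods and Tristani \cite{ALT} derived an incompressible Navier--Stokes--Fourier
system under the assumption $1-\alpha=O(\eps^2)$, and Jabin and Rey \cite{JR}
obtained pressureless gas dynamics in dimension one. We know of no published
derivation of fluid equations for hard spheres at fixed inelasticity in more
than one dimension.

Our main result, Theorem \ref{main}, gives such a derivation for every
$\alpha$. Let $F$ be the steady state of \eqref{HE} with unit mass and zero
momentum. For initial data analytic in $x$, with no assumption of closeness to
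equilibrium, we prove that on a fixed time interval
\[
f(t,x,v)=\rho^2F\big(\rho^{1/3}(v-V)\big)+O\big(\eps+e^{-\gamma t/\eps}\big),
\]
where $\rho(t,x)$ and $V(t,x)$ solve
\begin{equation}\label{Euler}
\begin{gathered}
\partial_t\rho+\dv(\rho V)=0,\qquad
\partial_t(\rho V)+\dv(\rho V\otimes V)+\nabla p(\rho)=0,\\
p(\rho)=\theta\rho^{1/3},\qquad \theta=\tfrac13\int F|v|^2\,dv .
\end{gathered}
\end{equation}
Temperature is not an independent field: the balance between heating and
dissipation sets it to $\theta\rho^{-2/3}$. The exponent $1/3$ also appears in
the one-dimensional quasi-elastic model of \cite{BCGP}. Theorem \ref{newton}
identifies the next order as a Newtonian viscous stress. Transport coefficients
for the heated gas were computed formally in \cite{GM}.

For elastic collisions the analytic setting goes back to Nishida \cite{Ni} and
Ukai and Asano \cite{UA}, and the use of truncated expansions and initial layers
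to Caflisch \cite{Ca} and Lachowicz \cite{La}. We follow that general plan. The
difficulty here is that $F$ is not explicit and the linearized operator has no
known symmetry. We replace the $H$-theorem by two estimates. The first shows
that the quadratic form with kernel $|v-w|^3$ decreases on the difference of two
solutions with equal energies. Applied to a solution and its rotations, it
forces isotropy. The second shows that the Newtonian potential of the difference
of two radial solutions decays in $L^1$. Both are in the spirit of the
contractive metrics known for Maxwell models \cite{CT}, and the first is related
to the energy distances of statistics \cite{SR}.

Section 1 fixes notation and treats a linear equation. Sections 2 and 3 contain
the two estimates. Section 4 deduces the relaxation properties of \eqref{HE} for
all $\alpha$. The Euler limit is proved in Section 5 and the viscous correction
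in Section 6.

\section{Preliminaries}

\subsection{The collision operator}
Throughout the paper,
\[
\beta=\frac{1+\alpha}2,\qquad b=1-\beta\in(0,\tfrac12),\qquad
c=1-b^2,\qquad \lambda=\frac\beta c=\frac1{1+b}\in(\tfrac23,1).
\]
The letters $C,\kappa,\gamma$ denote positive constants that may change from
line to line, and $\Delta=\Delta_v$. With $u=v-v_*$ and $\sigma\in S^2$, the
post-collisional velocities are
$v'=v+\frac\beta2(|u|\sigma-u)$ and $v_*'=v+v_*-v'$. We use the symmetric
bilinear form of $Q$:
\begin{equation}\label{Q}
\begin{gathered}
\int Q(f,g)\,\varphi\,dv=\frac12\iint f g_*\,|u|\,A\varphi(v,v_*)\,dv\,dv_*,\\
A\varphi=\mean_\sigma\big[\varphi(v')+\varphi(v_*')\big]-\varphi(v)-\varphi(v_*).
\end{gathered}
\end{equation}
Equivalently, $v'=v-\beta(u\cdot n)n$, and $|u|\mean_\sigma$ is replaced by
$2\mean_n|u\cdot n|$, with $n$ uniform on $S^2$. The operator $A$ annihilates
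affine functions, and $A|\cdot|^2=-\beta b|u|^2$. The gain part of $Q$ is
denoted by $Q^+$.

Let $\jap v=(1+|v|^2)^{1/2}$, and let $L^1_k$ be the space with norm
$\|h\|_k=\int|h|\jap v^k\,dv$. Put $\mm(h)=\int h\,(1,v)\,dv$ and
$Z_k=\{h\in L^1_k:\mm(h)=0\}$. By \eqref{Q}, $\mm(Q(f,g))=0$ and
\begin{equation}\label{bil}
\|Q(f,g)\|_k\le C\big(\|f\|_{k+1}\|g\|_k+\|f\|_k\|g\|_{k+1}\big).
\end{equation}
We write
\[
\nu_G=|\cdot|*G,\qquad L_Gh=\Delta h+2Q(G,h).
\]
The difference of two solutions $f,g$ of \eqref{HE} satisfies
$\partial_th=L_Gh$ with $G=(f+g)/2$.

\subsection{Homogeneous solutions and similarity}
We use the following results of
\cite[Lemma 3.5, Theorems 5.1, 5.2, 6.1]{GPV}. Let $k\ge3$ and
$0\le f_0\in L^1_k\cap L^2$. Then \eqref{HE} has a unique nonnegative solution.
It conserves $\mm$, is bounded in $L^1_k$ and is locally integrable in time in
$L^1_{k+1}$. For $t\ge1$ it is bounded in the Schwartz class $\mathcal S$,
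together with its time derivatives. There is also a steady solution
$0\le F\in\mathcal S$ with $\mm(F)=(1,0)$.

Fix such an $F$. For $U=(\rho,\rho V)$ with $\rho>0$, the function
\[
F_U(v)=\rho^2F\big(\rho^{1/3}(v-V)\big)
\]
is a steady solution with $\mm(F_U)=U$. We abbreviate $L=L_F$ and
$L_U=L_{F_U}$. The operator $L_U$ is conjugate to $\rho^{2/3}L$ by a translation
and a dilation.

\subsection{A linear equation}
The next lemma combines Povzner's inequality with the sign cancellation of
Arkeryd \cite{Ar}.

\begin{lemma}\label{lin}
Let $k\ge3$. Let $G(t,x,v)\ge0$ satisfy $\|G\|_0\ge\rho_->0$ and
$\|G\|_{k+1}\le M$ for all $t,x$. For data in $L^1_xL^1_k$ and
$S\in L^1_{t,x}L^1_k$, the equation
$\partial_th+v\cdot\nabla_xh=\eps^{-1}L_Gh+S$ has a unique solution in
$C_tL^1_xL^1_k\cap L^1_{t,x}L^1_{k+1}$ on bounded time intervals. It satisfies
\[
\frac d{dt}\int\|h\|_k\,dx\le
\int\Big(\frac{C\|h\|_0-\kappa\|h\|_{k+1}}\eps+\|S\|_k\Big)dx,
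\]
where $\kappa,C$ depend only on $\alpha,k,\rho_-,M$. The same holds without the
variable $x$.
\end{lemma}

\begin{proof}
Write $v'=v_*+|u|z_1$ and $v'_*=v_*+|u|z_2$. Since $|z_1|^2+|z_2|^2\le1$, the
number $\gamma_k=\mean_\sigma(|z_1|^k+|z_2|^k)$ is less than $1$. From
$\jap{v'}\le|z_1|\jap v+2\jap{v_*}$ and the same bound for $v'_*$ we get
\[
|u|\Big(\mean_\sigma\big[\jap{v'}^k+\jap{v_*'}^k\big]+\jap{v_*}^k-\jap v^k\Big)
\le-(1-\gamma_k)\jap v^{k+1}+C\jap v^k\jap{v_*}^{k+1}.
\]
Let $Ph=2Q^+(G,h)+G\nu_h$. Then $P$ is a positive operator and
$|2Q(G,h)+\nu_Gh|\le P|h|$. By the last display and interpolation,
\[
\int\big(h\,\Delta\jap v^k+(Ph-\nu_Gh)\jap v^k\big)\,dv\le C\|h\|_0-\kappa\|h\|_{k+1}
\qquad(h\ge0).
\]
Expand the solution in a Duhamel series about the positive evolution generated
by $-v\cdot\nabla_x+\eps^{-1}(\Delta-\nu_G)$. This series is dominated by the
one built from $P$, $|h(0)|$ and $|S|$, whose partial sums are bounded in the
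stated space by the last inequality. This gives existence. Kato's inequality for
$|h|$ gives the estimate, and hence uniqueness.
\end{proof}

\section{Decay of anisotropy}

For real $h\in Z_4$ put
\[
\mathcal E(h)=\iint|v-w|^3h(v)h(w)\,dv\,dw,\qquad
\mathcal D(h)=-\iint|v-w|\,h(v)h(w)\,dv\,dw .
\]
These are positive multiples of $\int|\hat h|^2|\xi|^{-6}d\xi$ and
$\int|\hat h|^2|\xi|^{-4}d\xi$, so both are positive definite.

\begin{proposition}\label{aniso}
Let $G(t)\ge0$ be bounded in $L^1_5$. Let $h\in C_tZ_4\cap L^1_{t,\rm loc}L^1_5$
be a real solution of $\partial_th=L_Gh$ with $\int h|v|^2dv=0$ for all $t$.
Then
\[
24\int_0^\infty\mathcal D(h(t))\,dt\le\mathcal E(h(0)).
\]
\end{proposition}

The proof diagonalizes collisions with a particle at rest. Let $v_*=0$ and
$|v|=1$. Then $|v'_*|=\beta t$, where $t$ is the cosine of the angle between
$v'_*$ and $v$ and has density $2t$ on $[0,1]$. For $r=|v'|$, the square $r^2$
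is uniform on $[b^2,1]$, and the angle between $v'$ and $v$ has cosine
$\chi(r)=(r^2+b)/((1+b)r)$.

Let $Y$ be a spherical harmonic of degree $l$ and $P_l$ the Legendre polynomial.
For $\varphi=|v|^sY$ with $\re s>0$, the Funk--Hecke formula gives
$A\varphi(v,0)=(g_l(s)-1)\varphi(v)$, where
\begin{equation}\label{gl}
g_l(s)=2\beta^s\int_0^1t^{s+1}P_l(t)\,dt+\frac2c\int_b^1r^{s+1}P_l(\chi(r))\,dr .
\end{equation}
Also $\Delta^3\varphi=-\mu_l(s)|v|^{-6}\varphi$, where
\[
\mu_l(s)=(l-s)(l+2-s)(l+4-s)(l+1+s)(l-1+s)(l-3+s).
\]

\begin{lemma}\label{symbol}
We have $g_2(1)<1$. For all $l\ge0$ and real $\tau\ne0$,
\[
\re\frac{1-g_l(1+i\tau)}{\mu_l(1+i\tau)}\ge0 .
\]
\end{lemma}

\begin{proof}
Put $z=i\tau$ and $g_l=g_l(1+z)$. The number $1/\mu_l(1+z)$ is a positive
multiple of
\[
N_l=\frac{(l-1+z)(l+1+z)(l+3+z)}{(l-2+z)(l+z)(l+2+z)} .
\]
The integrals $I_l=\int_0^1t^{2+z}P_l\,dt$ are given by
\[
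I_0=\frac1{3+z},\qquad I_1=\frac1{4+z},\qquad I_l=\frac{4-l+z}{l+3+z}\,I_{l-2}.
\]
We shall use the bounds
\[
-|\log w|\le\re\frac{w^z}z\le\frac{|\log w|}4\quad(0<w<1),\qquad
\mean r\le\frac23+\frac{2b}9 .
\]
The second one gives $g_2(1)\le\frac4{15}\beta+\frac23+\frac29b<1$.

\emph{Case $l=0$.} Here $N_0$ is a positive multiple of $(3+z)/z$, and
\[
\re\frac{(1-g_0)(3+z)}z=1-2\beta\re\frac{\beta^z}z+\frac{2b^3}c\re\frac{b^z}z
\ge1-0.18-0.24>0 .
\]

\emph{Case $l=1$.} Here $N_1$ is a positive multiple of
$N=(2+z)(4+z)/(z(3+z))$. The integrals in \eqref{gl} are elementary, and partial
fractions give
\begin{align*}
\re\,(1-g_1)N=1&+\re\frac{1-2\lambda^2}{3(3+z)}
-\frac{2\beta}3\re\Big[\beta^z\Big(\frac2z+\frac1{3+z}\Big)\Big]\\
&+\frac{2b^3\lambda^2}{3\beta}\re\Big[b^z\Big(\frac{4+2b}z-\frac\beta{3+z}\Big)\Big].
\end{align*}
The last three terms are at least $-1/9$, $-0.34$ and $-0.27$. For the last one,
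the bound obtained term by term is worst at $b=1/2$. The sum is therefore
positive.

\emph{Case $l=2$.} In the same way,
\begin{align*}
\re\,(1-g_2)N_2=1&+\re\Big[\frac{\frac34-3b\lambda^3}{2+z}+\frac{\frac38-\frac32\lambda^3}{4+z}\Big]
-\frac\beta2\re\Big[\beta^z\Big(\frac1z+\frac3{4+z}\Big)\Big]\\
&+b^3\lambda^3\re\Big[b^z\Big(\frac{b^2+5b+10}{2\beta z}-\frac3{2+z}-\frac{3b}{2(4+z)}\Big)\Big].
\end{align*}
We have $3b\lambda^3\le4/9$ and $\re\frac1{2+z}\ge\frac12\re\frac1{4+z}$. So the
second term is at least $(\frac34-\frac32\lambda^2)\re\frac1{4+z}\ge-\frac3{16}$.
The third is at least $-\beta(3+|\log\beta|)/8\ge-\frac38$. The fourth is at
least
\[
-b^3\lambda^3\Big(\frac{(b^2+5b+10)|\log b|}{2\beta}+\frac32+\frac{3b}8\Big)\ge-0.39,
\]
the worst case being again $b=1/2$. The sum exceeds $0.04$.

\emph{Case $l\ge3$.} It suffices to show $|g_l|\le\cos\arg N_l$. Take $\tau>0$.
Then
\[
|\arg N_l|=\sum_{a=l-2,\,l,\,l+2}\arctan\frac\tau{a(a+1)+\tau^2}
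\]
is largest for $l=3$, and
\[
\tan|\arg N_3|=\frac{3\tau^5+87\tau^3+444\tau}{\tau^6+41\tau^4+400\tau^2+720}\le0.57 .
\]
The inequality follows by adding $3\tau^5\le0.57\tau^6+4\tau^4$,
$87\tau^3\le19\tau^4+100\tau^2$ and $444\tau\le128\tau^2+400$. Hence
$\cos\arg N_l\ge0.868$.

By the recursion, $|I_l|\le\max(|I_3|,|I_4|)$. Moreover
\[
2|I_3|=\frac{2|1+z|}{|4+z||6+z|}\le\frac2{\sqrt{15}+\sqrt{35}}<0.21,\qquad
2|I_4|\le\frac{2|z|}{|5+z||7+z|}\le\frac16 .
\]
Laplace's integral for $P_l$ gives $|P_l(\chi)|\le1-\frac12(1-\chi^2)$. Also
$r(1-\chi^2)\ge\lambda^2(1-r^2)(r^2-b^2)$, and the right side has mean
$\beta^2/6$. Therefore
\[
|g_l|\le0.21\beta+\frac23+\frac{2b}9-\frac{\beta^2}{12}\le0.862 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{aniso}]
Let $\varphi=|\cdot|^3*h$. Since $\Delta|v|^3=12|v|$,
\[
\frac12\frac d{dt}\mathcal E(h)=-12\mathcal D(h)+\int G_*\int h\,|u|\,A\varphi(v,v_*)\,dv\,dv_* .
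\]
The conditions $\int h\,(1,v,|v|^2)\,dv=0$ are invariant under translations. It
is therefore enough to prove that they imply
\[
B(h):=\int h\,|v|\,A\varphi(v,0)\,dv\le0 .
\]
The form $B$ is continuous on $L^1_4$, and different spherical harmonics are
orthogonal for it. By density we may assume $h=h(r)Y$, where
$h(r)\in C_c^\infty(0,\infty)$ and $Y$ is a real normalized harmonic of degree
$l$. Set $M(s)=\int h(r)r^{s+2}dr$. This function is entire and decays rapidly
on vertical lines.

Subtract from $\varphi$ its first order Taylor polynomial at $0$, which does not
change $A\varphi$. The result $\varphi(r)Y$ is $O(r^2)$ at the origin and $O(r)$
at infinity. Since $\Delta^3|v|^3=-96\pi\delta$,
\[
\int_0^\infty\varphi(r)r^{-s-1}dr=\frac{96\pi M(3-s)}{\mu_l(s)},\qquad1<\re s<2 .
\]
Mellin inversion on any line $s=s_0+i\tau$ in this strip yields
\[
B(h)=-48\int_\R\frac{1-g_l(s)}{\mu_l(s)}\,M(1+s)M(3-s)\,d\tau .
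\]
Let $s_0\downarrow1$, so that $M(1+s)M(3-s)$ becomes $|M(2+i\tau)|^2$. On the
limiting line $\mu_l$ vanishes only at $s=1$, only for $l\le2$, and the zero is
simple.

For $l=0$ the singularity is removable, because $M(2)=0$ by the energy
condition. For $l=1$ it is removable because $g_1(1)=1$. For $l=2$ we have
$\mu_2(s)\sim120(s-1)$, and the integral tends to its principal value plus
$\pi(1-g_2(1))M(2)^2/120$. In all cases Lemma \ref{symbol} gives $B(h)\le0$.
\end{proof}

\section{Contraction for radial functions}

Proposition \ref{aniso} does not compare solutions with different energies. For
radial solutions the following estimate does. Put
$\K\varphi(v)=\int G_*|u|A\varphi\,dv_*$.

\begin{proposition}\label{radial}
Let $0\le G\in L^1_3$ be radial, and let $\varphi$ be smooth and radial with
bounded Laplacian. Then almost everywhere
\[
\big|\Delta\K\varphi+\nu_G\,\Delta\varphi\big|
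\le\Big(1-\frac{\beta b}4\Big)\nu_G\sup|\Delta\varphi| .
\]
\end{proposition}

\begin{proof}
By linearity we may take for $G$ the uniform probability on the sphere
$|v_*|=q$. With $r=|v|$ and $\nu=\nu_G(r)$,
\[
rq\nu=q(r^2+q^2/3)\quad(r>q),\qquad rq\nu=r(q^2+r^2/3)\quad(r<q).
\]

\emph{Step 1. Explicit formulas.} The components $x=v\cdot n$ and
$x_*=v_*\cdot n$ are independent and uniform on $[-r,r]$ and $[-q,q]$. With
$a=x-x_*$, we get $2rq\,\K\varphi=W(r,q)+W(q,r)$, where
\[
W(r,q)=\int_{-q}^q\int_{-r}^r|a|\Big[\varphi\big(\sqrt{r^2-2\beta ax+\beta^2a^2}\big)-\varphi(r)\Big]dx\,dx_* .
\]
Since $\Delta=r^{-1}\partial_r^2r$, we have
$rq(\Delta\K\varphi+\nu\Delta\varphi)=K+K^*$, where
\[
K=\tfrac12\partial_r^2\,W(r,q)+rq\nu\,\Delta\varphi,\qquad
K^*=\tfrac12\partial_r^2\,W(q,r).
\]
Introduce
\begin{align*}
S(a)&=\sqrt{r^2+2\beta qa-ca^2},& t_\pm&=S(q\pm r)=|br\mp\beta q|,\\
T(a)&=\sqrt{q^2+2\beta ra-ca^2},& s_\pm&=T(r\pm q)=|\beta r\mp bq| .
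\end{align*}
Then $t_-^2-t_+^2=s_-^2-s_+^2=4\beta b\,rq$.

Let $\Gamma$ be an even primitive of $s\varphi(|s|)$. Integration in $x$ at
fixed $a$ gives
\[
W(r,q)=\frac2\beta\int_{q-r}^{q+r}\!\sgn(a)\,\Gamma(S)\,da
-\frac2\beta\int_{r-q}^{r+q}\!\sgn(a)\,\Gamma(r-\beta a)\,da-2rq\nu\,\varphi(r).
\]
Directly from the definition,
\[
\tfrac12\partial_r\,W(q,r)=\int_{r-q}^{r+q}|a|\big(\varphi(T)-\varphi(q)\big)da .
\]
The first derivatives in $r$ are continuous across $r=q$. Differentiating
further, we find
\begin{align}
K&=\frac1\beta\int_{q-r}^{q+r}\sgn(a)\Lambda(S)\,da+A_+\varphi(t_+)+\sgn(q-r)A_-\varphi(t_-)-J,\label{K}\\
K^*&=(r+q)\big(\varphi(s_+)-\varphi(q)\big)-|r-q|\big(\varphi(s_-)-\varphi(q)\big)\notag\\
&\qquad+\beta\int_{r-q}^{r+q}a|a|\,\frac{\varphi'(T)}T\,da .\label{Kstar}
\end{align}
Here $\Lambda(s)=\varphi(s)+r^2\varphi'(s)/s$,
$A_\pm=r/\beta+b(br\mp\beta q)/\beta^2$, and
\[
J=\begin{cases}2q\,\varphi(r)+2q\big(r-q^2/(3r)\big)\varphi'(r),&r>q,\\[2pt]
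(2+2\beta^{-2})\,r\varphi(r)+\frac43r^2\varphi'(r),&r<q.\end{cases}
\]
Both $K$ and $K^*$ vanish when $\varphi$ is constant.

\emph{Step 2. Reduction to a lower bound.} If $\varphi$ is radial and
subharmonic, then $\varphi$ and $m(s)=s^2\varphi'(s)\ge0$ are nondecreasing. Let
$\varphi_0(s)=s^2/6$. Say that a linear functional $\Phi$ has \emph{defect at
most} $d$ if there is a linear functional $\Phi_1$ such that
$\Phi_1[\varphi_0]\le d$, and $\Phi_1$ and $\Phi+\Phi_1$ are nonnegative on
subharmonic $\varphi$. For $s<t$, the functionals $\varphi(s)-\varphi(t)$ and
$m(s)-m(t)$ have defects at most $(t^2-s^2)/6$ and $(t^3-s^3)/3$.

If $|\Delta\varphi|\le1$, then $\varphi_0\pm\varphi$ are subharmonic, and so
$|\Phi[\varphi]|\le\Phi[\varphi_0]+2d$. From
$|u|A\varphi_0=-\beta b|u|^3/6$ we get
$(K+K^*)[\varphi_0]=(1-2\beta b)\,rq\nu$. It thus suffices to show that
\begin{equation}\label{defect}
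K+K^*\ \text{ has defect at most }\ \tfrac78\,\beta b\,rq\nu .
\end{equation}
From now on $\varphi$ is subharmonic. We put $y=a-\lambda q$, so that
$S^2=r^2+c(\lambda^2q^2-y^2)$. Since $c^{-1/2}\ge1+b^2/2$, for $y>0$ we have
\begin{equation}\label{H}
H(y):=\frac1\beta\Big(y+\frac{r^2}{cy}\Big)-(1+\beta^{-2})\,r\ge-\frac{b^3}{\beta^2}\,r\ge-\frac r2 .
\end{equation}

\emph{Step 3. The case $r>q$.} As $S$ is even in $y$, the integral in \eqref{K}
reduces to the intervals $|y|\le\lambda q$ and $|y-r|\le(1-\lambda)q$. On the
second one we change to the variable $s=S$. This gives $K=K_1+K_2$, with
\begin{align*}
K_1&=\frac1\beta\int_{-\lambda q}^{\lambda q}\big(\Lambda(S)-\varphi(r)\big)dy
-2q\Big(r-\frac{q^2}{3r}\Big)\varphi'(r),\\
K_2&=\int_{t_+}^{t_-}\Big(H(y)-\frac{qb^2}c\Big)\varphi'(s)\,ds
+\frac{2qb^2}c\big(\varphi(r)-\varphi(t_+)\big).
\end{align*}
Since $t_-\le r$, \eqref{H} gives $K_2\ge-\frac r2(\varphi(t_-)-\varphi(t_+))$.
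So $K_2$ has defect at most $\beta b\,qr^2/3$.

In $K_1$ we have $S\ge r$, and monotonicity of $m$ gives
\[
\Lambda(S)-\varphi(r)\ge m(r)\Big(\frac1r-\frac1S+\frac{r^2}{S^3}\Big)
\ge\frac{m(r)}r\Big(1-\frac{S^2-r^2}{r^2}\Big).
\]
The mean of $S^2-r^2$ is $\frac23c\lambda^2q^2$. Using $c\le1$ and
$2\lambda^2-1\le\beta\lambda^2$, we obtain
\[
K_1\ge-d_0\,m(r),\qquad d_0=\tfrac23\beta\lambda^2(q/r)^3 .
\]

Next we integrate by parts in \eqref{Kstar}, using
$\partial_a\varphi(T)=-c(a-\lambda r)\varphi'(T)/T$:
\begin{align*}
K^*={}&(\lambda^2+\lambda-1)\,r\big(\varphi(s_-)-\varphi(s_+)\big)
+(1-\lambda)q\big(\varphi(s_+)+\varphi(s_-)-2\varphi(q)\big)\\
&+\lambda\int_{r-q}^{r+q}\big(\varphi(T)-\varphi(q)\big)da
+\beta\lambda^2r^2\int_{r-q}^{r+q}\frac{m(T)}{T^3}\,da .
\end{align*}
The first term is nonnegative. We have $s_-\ge q$ and $T\ge s_+\ge(\beta-b)q$.
Also $T<q$ only for $a>2\lambda r$, hence on a set of length at most
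$2(1-\lambda)q$. So the second and third terms add up to at least
$-(1-\lambda)(1+2\lambda)q\,(\varphi(q)-\varphi(s_+))_+$. As
$1-(\beta-b)^2=4\beta b$, their defect is at most
$\frac23(1-\lambda)(1+2\lambda)\beta b\,q^3$.

Since $T^2\le2r^2$, the last term is at least $d_0\mean_am(T)$. Now $T^2$ is
concave in $a$, with end values $s_\pm^2\le r^2$. Hence the last term and $K_1$
together have defect at most
\[
\frac{d_0}3\mean_a(r^3-T^3)_+\le\frac{d_0r}2\Big(r^2-\frac{s_+^2+s_-^2}2\Big)
\le d_0br^3=\frac23\lambda^2\beta b\,q^3 .
\]
Because $(1-\lambda)(1+2\lambda)+\lambda^2\le11/9$, the total defect is at most
$\beta b\,q(\frac13r^2+\frac{22}{27}q^2)$. This proves \eqref{defect} for $r>q$.

\emph{Step 4. The case $r<q$.} Now $t_+=\beta q-br$, $t_-\ge r$ and
$A_\pm=r/\beta\mp bt_\pm/\beta^2$. Write
\[
K=\int_0^\infty D(s)\varphi'(s)\,ds-\tfrac43m(r).
\]
For $s<r$, the density $D$ vanishes unless $s>t_+$, in which case
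$D=H(y)+qb^2/c\ge-r/2$. As $t_+\ge(\beta-b)r$, this part has defect at most
$\beta b\,r^3/3$.

For $s>r$ we have $D\ge0$, because $A_->0$ and $A_++A_->0$. Hence
$\int_r^\infty D\varphi'\,ds\ge\Xi\,m(r)$, where $\Xi$ is the value of the first
three terms of \eqref{K} at $\varphi=(1/r-1/s)_+$. We claim that $\Xi\ge4/3$.

The set $\{a\in[q-r,q+r]:S>r\}$ is an interval of length at least $2\lambda r$.
Put $w=r/S$ and $X=r/t_-\le1$. With means taken over this interval,
\[
\Xi\ge1-X+2\big(1-\mean(w-w^3)\big).
\]
The interval begins at $y_0=(1-\lambda)q-r\ge-\lambda r$, and
$S^2=t_-^2+c(y_0^2-y^2)$ on it. Therefore $\mean S^2\le t_-^2+\frac23r^2$. On
$(0,1]$ we have $w-w^3\le\min(0.385,\,0.186\,w^{-2})$. For $X\le0.89$ the first
bound gives $\Xi\ge1.34$. For $0.89\le X\le1$ the second gives
$\Xi\ge2.752-X-0.372X^{-2}\ge1.38$, by concavity in $X$. The claim follows.

Finally write $K^*=\int_0^\infty D^*(s)\varphi'(s)\,ds$, and note that
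$s_+\le s_-\le q$. The equation $T(a)=s$ has the roots $a=\lambda r\pm y_*$ with
$y_*\ge0$. From \eqref{Kstar}, $D^*=0$ for $s<s_+$ and $D^*\ge0$ for $s>q$. On
$(s_-,q)$ both roots contribute, and
\[
D^*=(4\lambda^2-2)\,r\ge-\beta b\,r .
\]
On $(s_+,s_-)$ we have $y_*\ge q-(1-\lambda)r$, and
\[
D^*=\frac{\lambda(y_*+\lambda r)^2}{y_*}-r-q
\ge-(1-\lambda)q+(3\lambda^2-\lambda-1)r\ge-\frac23q .
\]
So $K^*$ has defect at most $(\frac16+\frac49)\beta b\,rq^2$. The total defect
is at most $\beta b\,r(\frac13r^2+\frac{11}{18}q^2)$. This proves \eqref{defect}
for $r<q$.
\end{proof}

\begin{corollary}\label{radcor}
Let $G(t)\ge0$ be radial and bounded in $L^1_5$, with $\nu_G(0)\ge\nu_0>0$. Let
$h\in C_tZ_4\cap L^1_{t,\rm loc}L^1_5$ be a real radial solution of
$\partial_th=L_Gh$. Then
\[
\|\Delta^{-1}h(t)\|_0\le e^{-\beta b\nu_0t/4}\,\|\Delta^{-1}h(0)\|_0 .
\]
\end{corollary}

\begin{proof}
Let $\Psi=\Delta^{-1}h$. By Newton's theorem,
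\[
\Psi(v)=\frac1{4\pi}\int_{|w|>|v|}\Big(\frac1{|v|}-\frac1{|w|}\Big)h(w)\,dw,
\]
so $\|\Psi\|_k\le C\|h\|_{k+2}$. We have
$\partial_t\Psi=\Delta\Psi-\nu_G\Psi+\Sigma$, where
$\Sigma=2\Delta^{-1}Q(G,h)+\nu_G\Psi$. For a radial test function $\psi$ and
$\varphi=\Delta^{-1}\psi$,
\[
\int\Sigma\psi\,dv=\int\Psi\,(\Delta\K\varphi+\nu_G\psi)\,dv .
\]
Proposition \ref{radial} therefore gives
$\|\Sigma\|_0\le(1-\beta b/4)\|\nu_G\Psi\|_0$. The function $\nu_G$ is convex
and radial, so $\nu_G\ge\nu_0$. Kato's inequality completes the proof.
\end{proof}

\section{Relaxation to the steady state}

Applying Proposition \ref{aniso} to the stationary function $F-F\circ O$, with
$O$ a rotation, shows that $F$ is radial.

\subsection{The linearized equation}

\begin{lemma}\label{gap}
For each $k\ge4$ there are $C,\gamma>0$ such that
$\|e^{tL}h\|_k\le Ce^{-\gamma t}\|h\|_k$ for all $h\in Z_k$.
\end{lemma}

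\begin{proof}
By Lemma \ref{lin},
\[
\|e^{tL}h\|_k\le e^{-\kappa t}\|h\|_k+C\int_0^t\|e^{sL}h\|_0\,ds .
\]
For $s>0$, Duhamel's formula relative to the heat semigroup shows that $e^{sL}$
maps $L^1_k$ boundedly into $W^{1,1}\cap L^1_k$, hence compactly into $L^1_3$.
The semigroup also acts on $L^1_3$. So every bounded sequence in $L^1_k$ has a
subsequence which is Cauchy for the seminorm $\int_0^t\|e^{sL}h\|_0\,ds$. By
Nussbaum's formula \cite{Nu}, the essential spectral radius of $e^L$ on the
complex space $Z_k$ is at most $e^{-\kappa}$.

If the lemma failed, there would therefore be $0\ne h\in Z_k$ with
$e^{tL}h=e^{zt}h$ and $\re z\ge0$. The spherical average $\bar h$ and the
difference $h-\bar h$ satisfy the same relation, since $L$ commutes with
rotations. Corollary \ref{radcor}, applied to real and imaginary parts, gives
$\bar h=0$. Then $e^{tL}h$ has zero energy for all $t$, and Proposition
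\ref{aniso} gives $h=0$, a contradiction.
\end{proof}

By similarity, Lemma \ref{gap} holds for $L_U$, locally uniformly in $U$.
Following an idea of \cite{GMM}, we define for $k\ge4$ and a large constant
$K_0$
\[
\N_{U,k}(h)=\|h\|_k+K_0\int_0^\infty\|e^{sL_U}h\|_0\,ds,\qquad h\in Z_k .
\]
The integral is at most $C\|h\|_4$, so this norm is equivalent to $\|\cdot\|_k$.
Along the flow of $L_U$ the integral has derivative $-\|h\|_0$, which cancels
the positive term in Lemma \ref{lin}. Thus, if $G$ is as in that lemma and
$\partial_th=L_Gh+S$ with $h,S\in Z_k$, then
\begin{equation}\label{lyap}
\frac d{dt}\N_{U,k}(h)\le-\kappa\|h\|_{k+1}+C\|G-F_U\|_5\|h\|_5+C\|S\|_k .
\end{equation}
With $G=F_U$ and $S=0$ this shows that $L_U^{-1}=-\int_0^\infty e^{sL_U}ds$ is
bounded from $Z_k$ to $Z_{k+1}$.

Let $E_U=\partial_UF_U$. Then $L_UE_U=0$, and $\mm(E_Uz)=z$ for $z\in\R^4$. The
function $h=F_{U+z}-F_U-E_Uz$ solves
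\[
h=-L_U^{-1}Q(E_Uz+h,\,E_Uz+h).
\]
For small complex $z$ this equation is solved by contraction in $Z_{k+1}$. Hence
$U\mapsto F_U$ is analytic with values in every $L^1_k$. By a Neumann series,
$U\mapsto L_U^{-1}$ is analytic as well.

\subsection{The nonlinear equation}

\begin{theorem}\label{relax}
Let $f$ solve \eqref{HE} with $0\le f_0\in L^1_3\cap L^2$, $f_0\ne0$, and let
$U=\mm(f_0)$. For every $k$ there are $C,\gamma>0$ such that
$\|f(t)-F_U\|_k\le Ce^{-\gamma t}$ for $t\ge1$. In particular, $F_U$ is the only
steady state in this class with moments $U$.
\end{theorem}

\begin{proof}
We may assume $U=(1,0)$. For a rotation $O$, the difference $h=f-f\circ O$ has
zero mass, momentum and energy. By Proposition \ref{aniso}, $\mathcal D(h(t))$
is integrable on $[1,\infty)$. It is also uniformly continuous, so it tends to
$0$.

Any sequence $t_n\to\infty$ has a subsequence along which $f(t_n+\cdot)$
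converges in $\mathcal S$, locally uniformly in time. The limit $f_\infty$ is a
solution defined and bounded in $\mathcal S$ for all $t\in\R$. By the previous
paragraph it is radial. Apply Corollary \ref{radcor} to $f_\infty-F$ on
$[-t,0]$, with $\nu_0=\nu_F(0)/2$, and let $t\to\infty$. This gives
$f_\infty(0)=F$. Hence $f(t)\to F$ in $\mathcal S$.

For $h=f-F$ and $G=(f+F)/2$, the middle term of \eqref{lyap} is at most
$C\|h\|_5^2$. It is absorbed by the first term for large $t$, which gives the
exponential rate.
\end{proof}

\subsection{The initial layer}
We make the following assumption on the initial datum of \eqref{BE}.
\begin{itemize}
\item[(H)] The map $x\mapsto f_0(x,\cdot)$ is real analytic from $\T^3$ to
$L^1_7$. For each $x$, the function $f_0(x,\cdot)$ is nonnegative, belongs to
$L^2$ and has positive mass.
\end{itemize}
For example, any finite sum $\sum a_i(x)g_i(v)$ with analytic $a_i>0$ and
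nonzero $0\le g_i\in L^1_7\cap L^2$ satisfies (H). Put
$U_0(x)=\mm(f_0(x,\cdot))$. Let $F_{U_0(x)}+\ell(\tau,x)$ be the solution of
\eqref{HE} at time $\tau$ with datum $f_0(x,\cdot)$.

\begin{lemma}\label{layer}
Under {\rm(H)}, $\ell$ extends holomorphically in $x$ to a complex neighborhood
of $\T^3$, on which $\|\ell(\tau,x)\|_6\le Ce^{-\gamma\tau}$ for all $\tau\ge0$.
\end{lemma}

\begin{proof}
Fix $x^*\in\T^3$, and mark the objects at $x^*$ with a star. The solution
$f^*=F_{U_0^*}+\ell^*$ is nonnegative and bounded in $L^1_7$. By Theorem
\ref{relax}, $\ell^*$ decays exponentially in $L^1_7$. The difference
$h=\ell-\ell^*$ must solve
\[
\partial_\tau h=L_{f^*}h+2Q(F_{U_0}-F_{U_0^*},\,\ell^*+h)+Q(h,h),\qquad
h(0)=f_0-F_{U_0}-\ell^*(0).
\]
For small $\gamma$, \eqref{lyap} and Gronwall's lemma show that solutions of
$\partial_\tau h=L_{f^*}h+S$ in $Z_6$ satisfy
\[
\sup_\tau e^{\gamma\tau}\|h\|_6+\int_0^\infty e^{\gamma\tau}\|h\|_7\,d\tau
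\le C\Big(\|h(0)\|_6+\int_0^\infty e^{\gamma\tau}\|S\|_6\,d\tau\Big).
\]
By \eqref{bil}, for complex $x$ near $x^*$ the equation for $h$ is a contraction
in a small ball for the norm on the left. The contraction depends
holomorphically on $x$, and so does its fixed point. For real $x$ the fixed
point equals $\ell-\ell^*$, by Lemma \ref{lin} applied to the difference of the
two solutions. Compactness of $\T^3$ finishes the proof.
\end{proof}

\section{The Euler limit}

By the Cauchy--Kovalevskaya theorem, \eqref{Euler} has an analytic solution
$U=(\rho,\rho V)$ with $U(0)=U_0$ and $\rho>0$ on some interval $[0,T_0]$.

\begin{theorem}\label{main}
Let $\alpha\in(0,1)$ and let $f_0$ satisfy {\rm(H)}. There are
$T,\eps_0,C,\gamma>0$ with the following property. For $0<\eps\le\eps_0$,
equation \eqref{BE} has a unique nonnegative solution
$f^\eps\in C([0,T]\times\T^3;L^1_5)$ with datum $f_0$. For all $t\le T$ and all
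$x$,
\[
\big\|f^\eps(t,x)-F_{U(t,x)}-\ell(t/\eps,x)\big\|_5\le C\eps,\qquad
\|\ell(t/\eps,x)\|_5\le Ce^{-\gamma t/\eps}.
\]
The same estimates hold for each derivative in $x$, with $C$ depending on its
order.
\end{theorem}

\begin{proof}
\emph{Step 1. An approximate solution.} Write
$D_t=\partial_t+v\cdot\nabla_x$. Since $F$ is radial, the system \eqref{Euler}
says exactly that $\mm(D_tF_U)=0$. We can therefore define
\[
f_1=L_U^{-1}D_tF_U,\qquad f^a=F_U+\eps f_1+\ell ,
\]
where $\ell$ stands for $\ell(t/\eps,x)$. The residual
$e=D_tf^a-\eps^{-1}(\Delta f^a+Q(f^a,f^a))$ equals
\[
e=\eps D_tf_1-\eps Q(f_1,f_1)+v\cdot\nabla_x\ell-2Q(f_1,\ell)
-\frac2\eps\,Q(F_U-F_{U_0},\ell).
\]
By Section 4, all these functions are holomorphic in $x$ in a complex
neighborhood of $\T^3$ independent of $t$ and $\eps$. There, after decreasing
$\gamma$,
\begin{equation}\label{res}
\|e\|_5\le C\big(\eps+e^{-\gamma t/\eps}\big),\qquad\|f^a\|_6\le C .
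\end{equation}
For real $x$, the function $G=F_{U_0}+\ell$ is nonnegative, its mass is bounded
below, and
\begin{equation}\label{close}
\|f^a-G\|_6\le C(T+\eps)\qquad(t\le T\le T_0).
\end{equation}
We look for $f^\eps=f^a+R$. This amounts to
\begin{equation}\label{R}
D_tR=\eps^{-1}L_{f^a}R+S,
\end{equation}
with $S=\eps^{-1}Q(R,R)-e$ and $R(0)=-\eps f_1(0)$.

\emph{Step 2. Analytic norms.} Let $\delta(t)=\delta_0-\Lambda_0t$. We shall
choose $\delta_0$ small, then $\Lambda_0$ large, then
$T\le\delta_0/(2\Lambda_0)$ small. For multi-indices $n,n'$ with $|n'|\le3$ put
\[
w_{n,n'}=\frac{\delta(t)^{|n|}\delta_0^{|n'|}}{n!\,n'!},\qquad
\an h_k=\sum_{n,n'}w_{n,n'}\int_{\T^3}\|\partial_x^{n+n'}h\|_k\,dx .
\]
For functions of $x$ alone we write $\an h$. These norms have three properties.

(a) Differentiating the weights in time produces the term
$-\Lambda_0\an{\nabla h}_k$, where
$\an{\nabla h}_k=\sum_i\an{\partial_{x_i}h}_k$.

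(b) Let a coefficient be holomorphic and bounded by $M$ in a fixed neighborhood
of $\T^3$. By the Leibniz rule and Cauchy's estimates, multiplication by it has
norm at most $CM$. The terms in which at least one derivative falls on the
coefficient contribute at most $C\delta_0M$. Here $C$ does not depend on the
small number $\delta_0$.

(c) The space $W^{3,1}(\T^3)$ is an algebra and embeds in $C(\T^3)$, also for
vector-valued functions. Hence \eqref{bil} holds for the norms $\an\cdot_k$,
with a constant depending on $\delta_0$.

\emph{Step 3. The linear estimate.} We claim that \eqref{R}, with $R(0)$ and $S$
given, has a solution satisfying
\begin{equation}\label{key}
\|R\|_*:=\sup_{t\le T}\an R_5+\frac1{T+\eps}\int_0^T\an R_6\,dt
\le C_1\Big(\an{R(0)}_5+\int_0^T\an S_5\,dt\Big),
\end{equation}
where $C_1$ is independent of the small parameters $T$ and $\eps$.

First fix $\eps$. By \eqref{close} and \eqref{bil}, the operator
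$2Q(f^a-G,\cdot)$ is absorbed by the dissipative term of Lemma \ref{lin}. So the
solution exists. Difference quotients give its derivatives in $x$. They solve
the same equation, with additional sources involving only lower derivatives.
Apply Lemma \ref{lin} to them, sum over $|n|\le N$ using (a) and (b), and let
$N\to\infty$. This shows that $\sup\an R_5$, $\int\an R_6\,dt$ and
$\int\an{\nabla R}_5\,dt$ are finite, which justifies the summations below.

To obtain bounds uniform in $\eps$, decompose
\[
R=Em+g,\qquad m=\mm(R),\qquad E=E_{U(t,x)} .
\]
Then $g$ and all its $x$-derivatives have zero mass and momentum. Since
$L_UE=0$,
\begin{gather*}
\partial_tm=\mm(S-v\cdot\nabla_xR),\qquad D_tg=\eps^{-1}L_{f^a}g+S',\\
S'=S+2Q(f_1+\eps^{-1}\ell,\,Em)-D_t(Em).
\end{gather*}
Put $\omega(t)=1+\eps^{-1}e^{-\gamma t/\eps}$. Its integral over $[0,T_0]$ is
bounded uniformly in $\eps$. By (b),
\[
\an{\partial_tm}+\an{S'}_5\le
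C\big(\an S_5+\omega\an m+\an{\nabla m}+\an{\nabla g}_5\big).
\]
The derivative $g_{n,n'}=\partial_x^{n+n'}g$ satisfies
\[
D_tg_{n,n'}=\eps^{-1}L_Gg_{n,n'}+\eps^{-1}B_{n,n'}+\partial_x^{n+n'}S' .
\]
Here $B_{n,n'}$ consists of $2Q(f^a-G,g_{n,n'})$ and the commutator terms. By
\eqref{close} and (b),
\[
\sum w_{n,n'}\int\|B_{n,n'}\|_5\,dx\le C(\delta_0+T+\eps)\an g_6 .
\]
Consider the functional
\[
\mathcal Y(t)=\an m+\sum w_{n,n'}\int\N_{U_0(x),5}(g_{n,n'})\,dx ,
\]
which is equivalent to $\an R_5$. We differentiate it as in \eqref{lyap}.

In the part $\|\cdot\|_5$ of $\N$, the transport term disappears on integration
in $x$. In the other part we treat it as a source. The total source has zero
mass and momentum, and this part of $\N$ is bounded on $Z_4$. So the transport
term costs only
$C\|v\cdot\nabla_xg_{n,n'}\|_4\le C\|\nabla_xg_{n,n'}\|_5$. Finally,
$\|G-F_{U_0}\|_5\le Ce^{-\gamma t/\eps}$. Using (a), we obtain
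\begin{align*}
\frac{d\mathcal Y}{dt}\le{}&-\frac{\kappa-C(\delta_0+T+\eps)}\eps\,\an g_6
+C\omega\,\mathcal Y+C\an S_5\\
&+(C-\Lambda_0)\big(\an{\nabla m}+\an{\nabla g}_5\big).
\end{align*}
The constants do not depend on $\delta_0,\Lambda_0,T,\eps$. Take $\delta_0$, $T$
and $\eps$ so small that $C(\delta_0+T+\eps)\le\kappa/2$, and take
$\Lambda_0\ge C$. Gronwall's lemma bounds
$\sup\mathcal Y+\eps^{-1}\int_0^T\an g_6\,dt$ by the right side of \eqref{key}.
Since $\an R_6\le\an g_6+C\an m$, the claim follows.

\emph{Step 4. The nonlinear problem.} By \eqref{res},
$\an{R(0)}_5+\int_0^T\an e_5\,dt\le C_2\eps$. By (c),
\[
\int_0^T\eps^{-1}\an{Q(R,\tilde R)}_5\,dt\le
C(\delta_0)\,\frac{T+\eps}\eps\,\|R\|_*\|\tilde R\|_* .
\]
Therefore, if $T$ and $\eps_0$ are small, \eqref{key} makes \eqref{R} a
contraction in the ball $\|R\|_*\le2C_1C_2\eps$. As $\delta(t)\ge\delta_0/2$,
the fixed point and each of its $x$-derivatives are $O(\eps)$ in $L^1_5$,
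uniformly in $t$ and $x$. This proves the estimates of the theorem.

\emph{Step 5. Positivity and uniqueness.} Write $f^\eps=f_+-f_-$. Kato's
inequality gives
\[
(\eps D_t-\Delta)f_-\le2Q^+(f_+,f_-)-f_-\nu_{f_+}+f_-\nu_{f_-} .
\]
Integrate against $\jap v^2$ and use
$\jap{v'}^2+\jap{v'_*}^2\le\jap v^2+\jap{v_*}^2$. The result is
\[
\eps\frac d{dt}\int\|f_-\|_2\,dx\le C\big(1+\sup_x\|f^\eps\|_3\big)\int\|f_-\|_2\,dx,
\]
so $f_-=0$. The same computation for the absolute value of the difference of two
nonnegative solutions gives uniqueness.
\end{proof}

\section{The viscous correction}

Let $U^\eps=(\rho^\eps,\rho^\eps V^\eps)=\mm(f^\eps)$, and define the pressure
tensor
\[
\mathsf P^\eps=\int f^\eps\,(v-V^\eps)\otimes(v-V^\eps)\,dv .
\]
The fields $\rho^\eps,V^\eps$ satisfy the conservation laws in \eqref{Euler}
exactly, with $\nabla p$ replaced by $\dv\mathsf P^\eps$. By Lemma \ref{gap},
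the Green--Kubo coefficients
\[
\eta=\int v_1v_2\,L^{-1}(v_1\partial_2F)\,dv,\qquad
\zeta=\frac29\int|v|^2L^{-1}\dv_v(vF)\,dv
\]
are well defined for every $\alpha$.

\begin{theorem}\label{newton}
In the setting of Theorem \ref{main}, with $T$ and $\gamma$ decreased if
necessary,
\[
\|f^\eps-F_{U^\eps}-\eps f_1\|_4\le C\big(\eps^2+e^{-\gamma t/\eps}\big)
\]
on $[0,T]\times\T^3$. Let $\mathsf D^\eps$ be the traceless symmetric part of
$\nabla V^\eps$. Then, uniformly on the same set,
\[
\mathsf P^\eps=p(\rho^\eps)I-\eps(\rho^\eps)^{-1/3}
\big(2\eta\,\mathsf D^\eps+\zeta\,(\dv V^\eps)I\big)
+O\big(\eps^2+e^{-\gamma t/\eps}\big).
\]
\end{theorem}

\begin{proof}
For fixed $x$, the function $g$ of Step 3 satisfies
$\partial_tg=\eps^{-1}L_Ug+S''$, where
\[
S''=2Q(f_1+\eps^{-1}\ell,R)+\eps^{-1}Q(R,R)-e-v\cdot\nabla_xR-\partial_t(Em).
\]
Since $R$ and $\nabla_xR$ are $O(\eps)$ in $L^1_5$, we have
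$\|S''\|_4\le C(\eps+e^{-\gamma t/\eps})$. Apply \eqref{lyap} to
$\N_{U_0(x),4}$ with $G=F_{U(t,x)}$. Its middle term is at most $CT\|g\|_5$ and
is absorbed for small $T$. Thus $\|g\|_4\le C(\eps^2+e^{-\gamma t/\eps})$, with
a smaller $\gamma$. As $U^\eps=U+m$ and $F_{U+m}=F_U+Em+O(\eps^2)$, the first
estimate follows.

Since $\mm(f_1)=0$, it remains to compute $\int f_1\,v\otimes v\,dv$. At a point
where $\rho=1$ and $V=0$, the Euler equations give
\[
D_tF_U=-\sum_{i,j}\mathsf D_{ij}\,v_i\partial_jF
-\frac23(\dv V)\dv_v(vF)+(\text{terms odd in }v),
\]
where $\mathsf D$ is the traceless symmetric part of $\nabla V$. The operator
$L$ commutes with orthogonal transformations, so the odd terms do not
contribute, and
\[
\int f_1\,v\otimes v\,dv=-2\eta\,\mathsf D-\zeta(\dv V)I .
\]
At a general point, similarity supplies the factor $\rho^{-1/3}$. Finally
$U^\eps-U=O(\eps)$ in $C^1(\T^3)$, so $U$ may be replaced by $U^\eps$.
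\end{proof}

\section{Concluding remarks}

For the heated gas of hard spheres, inelasticity places no limit on the
hydrodynamic description of analytic flows over short times. The Euler equations
and the Newtonian stress law hold for every $\alpha\in(0,1)$.

The restrictions to analytic data and to a short interval have a common cause.
Lemma \ref{gap} concerns homogeneous perturbations, and we have not shown that
$L-i\xi\cdot v$ is stable for all wave vectors $\xi$. Analyticity makes this
unnecessary, because perturbations at the scale of the mean free path are
exponentially small. Such a stability statement is the natural next step toward
Sobolev data and the full lifespan of the Euler flow.

We have not determined the signs of $\eta$ and $\zeta$, which are expected to be
positive. The computations of Sections 2 and 3 are specific to three dimensions.
They also do not settle the long-time behavior of the freely cooling gas, where
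the contraction must outweigh the expansion caused by self-similar rescaling.

\begin{thebibliography}{99}
\bibitem{AL} R.~Alonso and B.~Lods, \emph{Uniqueness and regularity of steady
states of the Boltzmann equation for viscoelastic hard-spheres driven by a
thermal bath}, arXiv:1112.0096.
\bibitem{ALT} R.~Alonso, B.~Lods and I.~Tristani, \emph{Fluid dynamic limit of
Boltzmann equation for granular hard-spheres in a nearly elastic regime},
arXiv:2008.05173.
\bibitem{Ar} L.~Arkeryd, \emph{On the Boltzmann equation I, II}, Arch. Rational
Mech. Anal. 45 (1972).
\bibitem{BCGP} D.~Benedetto, E.~Caglioti, F.~Golse and M.~Pulvirenti, \emph{A
hydrodynamic model arising in the context of granular media}, Comput. Math.
Appl. 38 (1999).
\bibitem{Ca} R.~Caflisch, \emph{The fluid dynamic limit of the nonlinear
Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CT} J.~A.~Carrillo and G.~Toscani, \emph{Contractive probability
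metrics and asymptotic behavior of dissipative kinetic equations}, Riv. Mat.
Univ. Parma (7) 6 (2007).
\bibitem{GPV} I.~M.~Gamba, V.~Panferov and C.~Villani, \emph{On the Boltzmann
equation for diffusively excited granular media}, Comm. Math. Phys. 246 (2004);
arXiv:math/0302348.
\bibitem{GM} V.~Garz\'o and J.~M.~Montanero, \emph{Transport coefficients of a
heated granular gas}, Physica A 313 (2002).
\bibitem{GMM} M.~P.~Gualdani, S.~Mischler and C.~Mouhot, \emph{Factorization of
non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153
(2017).
\bibitem{JR} P.-E.~Jabin and T.~Rey, \emph{Hydrodynamic limit of granular gases
to pressureless Euler in dimension 1}, Quart. Appl. Math. 75 (2017).
\bibitem{La} M.~Lachowicz, \emph{On the initial layer and the existence theorem
for the nonlinear Boltzmann equation}, Math. Methods Appl. Sci. 9 (1987).
\bibitem{MM} S.~Mischler and C.~Mouhot, \emph{Stability, convergence to the
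steady state and elastic limit for the Boltzmann equation for diffusively
excited granular media}, Discrete Contin. Dyn. Syst. 24 (2009);
arXiv:0712.0124.
\bibitem{Ni} T.~Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann
equation to the level of the compressible Euler equation}, Comm. Math. Phys. 61
(1978).
\bibitem{vNE} T.~P.~C.~van Noije and M.~H.~Ernst, \emph{Velocity distributions
in homogeneous granular fluids: the free and the heated case}, Granular Matter 1
(1998).
\bibitem{Nu} R.~D.~Nussbaum, \emph{The radius of the essential spectrum}, Duke
Math. J. 37 (1970).
\bibitem{SR} G.~J.~Sz\'ekely and M.~L.~Rizzo, \emph{Energy statistics: a class
of statistics based on distances}, J. Statist. Plann. Inference 143 (2013).
\bibitem{Tr} I.~Tristani, \emph{Boltzmann equation for granular media with
thermal force in a weakly inhomogeneous setting}, J. Funct. Anal. 270 (2016);
arXiv:1311.5168.
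\bibitem{UA} S.~Ukai and K.~Asano, \emph{The Euler limit and initial layer of
the nonlinear Boltzmann equation}, Hokkaido Math. J. 12 (1983).
\bibitem{WM} D.~R.~M.~Williams and F.~C.~MacKintosh, \emph{Driven granular media
in one dimension: correlations and equation of state}, Phys. Rev. E 54 (1996).
\end{thebibliography}

\end{document}
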